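\documentclass[letterpaper,11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage{enumitem}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\csp}{\textsf{\textup{CSP}}\xspace}
\newcommand{\numcsp}{\textsf{\textup{\#CSP}}\xspace}
\newcommand{\np}{\textsf{\textup{NP}}\xspace}
\newcommand{\nump}{\textsf{\textup{\#P}}\xspace}
\newcommand{\ptime}{\textsf{\textup{P}}\xspace}
\newcommand{\fp}{\textsf{\textup{FP}}\xspace}
\newcommand{\maltsev}{Mal'tsev\xspace}
\newcommand{\strbal}{\textsc{Strong Balance}\xspace}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\size}[1]{\|#1\|}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
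\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\nnrats}{\mathbb{Q}_{\geq 0}}
\newcommand{\bD}{\bar{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}

\title{A Polynomial-Time Decidable Dichotomy for the\\
       Counting Constraint Satisfaction Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Bulatov (2008) proved that every counting constraint satisfaction
problem over a finite constraint language is in \fp or is \nump-complete.
Dyer and Richerby (2010) identified the tractable languages as the
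\emph{strongly balanced} ones, showed that recognising them is in \np, and
asked whether it is in \ptime. We prove that it is, with no bound on the size
of the domain or on the arities of the relations. The same holds for the
criterion of Cai, Chen and Lu for non-negative weights, for which the best
bound was also \np. We show, further, that a single algorithm solves all the
tractable cases in time polynomial in the language and the instance together.
For a fixed language, it counts the solutions of $m$ constraints in $n$
variables with $\bigO(mn^2)$ operations, against $\bigO(mn^4)$ for the
algorithm of Dyer and Richerby. Both results rest on a formula that recovers
any marginal of a balanced instance from its support and the marginals of
single variables. This allows the automorphism search in the earlier decision
procedures to be replaced by colour refinement. The proof includes a
self-contained polynomial-time construction of \maltsev polymorphisms.
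\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem (\csp) asks for an
assignment of values from a finite domain $D$ to a set of variables, such that
certain tuples of variables take values in certain relations. Graph colouring,
Boolean satisfiability and linear equations over a finite field all have this
form. The difficulty of the problem depends on the \emph{constraint language}
$\Gamma$, the set of relations that instances may use. For each finite
$\Gamma$, deciding whether a solution exists is in \ptime or is
\np-complete, by the theorem of Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}.

Our subject is the problem $\numcsp(\Gamma)$ of counting the solutions. For
example, if $\Gamma$ consists of linear equations modulo~2, Gaussian
elimination gives the answer. If it consists of the relation
$\{00,01,10\}$, we are counting independent sets in a graph, which is
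\nump-complete. Bulatov~\cite{Bul13} proved that every $\Gamma$ behaves like
one of these two examples. Dyer and Richerby~\cite{DR13} gave an elementary
proof, with a criterion for tractability that they called \emph{strong
balance}. Cai, Chen and Lu~\cite{CCL16} extended the dichotomy to non-negative
weights, where the criterion is called \emph{balance}, and Cai and
Chen~\cite{CC17} extended it to complex weights.

Each of these criteria is a condition on infinitely many instances, so it is a
separate problem to tell whether a given language satisfies it. Dyer and
Richerby placed this problem in \np for strong balance, and Cai, Chen and Lu
did so for balance. For complex weights, Liu and Meng~\cite{LM26} have
recently proved decidability, with no claim about running time. All three
procedures search for isomorphisms between powers of the language, with some
elements distinguished. Dyer and Richerby observed that their searches reduce
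to graph isomorphism, for which Babai~\cite{Bab16} has since given a
quasi-polynomial algorithm. They left open whether strong balance can be
recognised in polynomial time, and we know of no improvement on their bound of
\np.

We show that strong balance can be recognised in deterministic polynomial
time, and that the same is true of balance for non-negative weights. The
domain and the arities are part of the input. We also strengthen the tractable
half of the dichotomy in two ways. First, it holds \emph{uniformly}: one
algorithm takes a balanced language and an instance, and evaluates the
instance in time polynomial in their combined size. The analyses
in~\cite{DR13,CCL16} treat the domain as a constant. Second, for a fixed
language, the algorithm uses $\bigO(mn^2)$ operations on an instance with $n$
variables and $m$ constraints. The algorithm of~\cite{DR13} takes time
$\bigO(mn^4)$ to represent the solution set and then $\bigO(n^5)$ to count it,
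and its authors asked whether the latter can be reduced.
Lagerkvist~\cite{Lag26} has recently reduced the first stage to $\bigO(mn^2)$,
and we use his method to obtain the same bound for counting. Our results are
collected in Theorem~\ref{thm:main}.

A balanced language necessarily has a \maltsev polymorphism, though the
converse is false~\cite{DR13}, and our algorithms need to find one. Whether
this can be done in polynomial time is a question studied by Chen and
Larose~\cite{CL17}; see also Bodirsky and Wei{\ss}~\cite{BW26}.
Carbonnel~\cite{Car16} settled the conservative case. In a preprint of
November 2026, Delic and Syed~\cite{DS26} state that the existence of a
\maltsev polymorphism can be decided in polynomial time, using consistency
tests, and we claim no priority for that statement. We need the polymorphism
itself, for relations of unbounded arity, and we give a complete proof by a
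different method. Nothing below depends on~\cite{DS26}.

\subsection{Our proofs}

The only results that we use without proof are the hardness halves of the
known dichotomies and the equivalence of the criteria of~\cite{Bul13}
and~\cite{DR13}. The correctness of the algorithms depends on neither.

Call an instance balanced if every matrix obtained by choosing row variables
and column variables, and summing over the others, is made of blocks of rank
one. The entries of such a matrix are determined by its support and its row
and column totals, a fact which is central to~\cite{DR13}. Applying it to one
variable after another, we express the joint marginal of any sequence of
variables through its support and the marginals of single variables. So, to
count, we add the constraints one at a time and store only the $n|D|$
single-variable marginals. The supports are found by solving decision
problems.

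To recognise balance we follow~\cite{DR13} in passing to a power of the
language. Balance says that two ways of naming constants in the fifth power
cannot be distinguished by counting. By a method of Lov\'asz~\cite{Lov67},
this happens only if an automorphism takes one naming to the other. We do not
look for the automorphism. Instead, we ask only whether our counting algorithm
could distinguish the two namings. That algorithm is so local that the
question can be answered by colour refinement, in the manner of Weisfeiler and
Leman~\cite{WL68}, once tuples have been labelled by the primitive positive
formulae they satisfy. There is an apparent circularity, since the counting
algorithm is correct only for balanced instances. An induction on the number
of constraints removes it: balance of an instance justifies one more step of
the algorithm, and that step proves balance of the next instance.

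The labels are computed with a \maltsev polymorphism, which we construct in
stages. At stage $\ell$, we know a partial polymorphism that is good enough to
solve instances in which every variable has at most $\ell$ possible values. We
show that this lets us solve instances with $\ell+1$ possible values, and one
such instance describes the partial polymorphism for the next stage. The idea
of restricting variables to congruence classes and learning a quotient from
recursive calls is found in Zhuk's algorithm~\cite{Zhu20}. That of reusing
polymorphisms found for smaller problems appears in Carbonnel's
work~\cite{Car16}.

\subsection{Organisation of the paper}

Section~\ref{sec:defs} fixes notation. Section~\ref{sec:closed} collects what
we need about relations with a \maltsev polymorphism, and
Section~\ref{sec:maltsev} shows how to find such a polymorphism. In
Section~\ref{sec:counting} we define balance and derive the product formula.
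The main theorem and the counting algorithm are in
Section~\ref{sec:dichotomy}, and the test for balance is in
Section~\ref{sec:decide}. Section~\ref{sec:conclude} lists some open problems.

\section{Definitions and notation}
\label{sec:defs}

We put $[n]=\{1,\dots,n\}$. Weighted problems are not needed until
Section~\ref{sec:counting}, and are defined there.

\subsection{Relations and constraints}

The domain $D$ is a finite set of size $q\geq2$. Unless we say otherwise, $q$
is \emph{not} a constant. A constraint language $\Gamma$ is a finite set of
nonempty relations on $D$ of positive arity, each presented as a list of its
tuples. Its size $\size{\Gamma}$ is $q$ plus the total length of these lists.

An \emph{index sequence} is a sequence $J=(j_1,\dots,j_k)$ of elements of
$[n]$, possibly with repetitions. For an $n$-tuple $\bx$ we write
$\pr_J\bx=(x_{j_1},\dots,x_{j_k})$, and for a set $R$ of $n$-tuples we write
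$\pr_JR=\{\pr_J\bx:\bx\in R\}$. The concatenation of $I$ and $J$ is $(I,J)$.
For $i\in[n]$, the \emph{fork relation} $\sim_i$ of $R$ is defined by
\[
  a\sim_i b \iff \text{there are $\bg,\bh\in R$ that agree before
  position $i$ and have $g_i=a$, $h_i=b$.}
\]

An \emph{instance} $\Phi$ has variables $x_1,\dots,x_n$ and $m\geq0$
constraints. Each constraint has the form $\pr_I\bx\in H$, where $H\in\Gamma$,
and $I$ is called its \emph{scope}. The set of solutions is
$R_\Phi\subseteq D^n$, and $\size{\Phi}$ is $n$ plus the total length of the
scopes. We write $\Phi_s$ for the instance with the same variables and only
the first $s$ constraints.

\subsection{Definability}

A relation is \emph{primitive positive (pp) definable} if it is $\pr_JR_\Phi$
for some $\Phi$ and $J$. Since $J$ may have repetitions, it makes no
difference whether $\Gamma$ contains equality. An \emph{endomorphism} of
$\Gamma$ is a function $D\to D$ which, applied entrywise, maps each
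$H\in\Gamma$ into itself. It then maps each pp-definable relation into itself.

\subsection{Polymorphisms}

A \emph{\maltsev operation} on a set is a ternary operation $\ph$ satisfying
$\ph(a,b,b)=\ph(b,b,a)=a$. On a product of sets with \maltsev operations, we
apply the operations coordinatewise. A subset is \emph{closed} if it is closed
under $\ph$, and $\ph$ is a \emph{\maltsev polymorphism} of $\Gamma$ if every
$H\in\Gamma$ is closed. Singletons are closed, as are intersections, products
and projections of closed sets.

A \emph{congruence} of a closed set $A$ is an equivalence relation $\theta$ on
$A$ that is closed as a subset of $A^2$. Its classes are closed, and $\ph$
induces a \maltsev operation on $A/\theta$. Images and preimages of closed
sets under $A\to A/\theta$ are closed.

\subsection{Complexity}

All algorithms are deterministic. Explicit time bounds refer to a random
access machine with words of logarithmic length, and arithmetic on longer
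integers is counted separately. Hardness for \nump is with respect to
polynomial-time Turing reductions.

\section{The structure of closed relations}
\label{sec:closed}

The first lemma is standard; see~\cite{BD06,DR13}.

\begin{lemma}\label{lem:rect}
Let $R\subseteq A_1\times\dots\times A_n$ be closed.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item If $n=2$, the sets $R(a)=\{b:(a,b)\in R\}$ are pairwise equal or
  disjoint. If none is empty, the relation $R(a)=R(a')$ is a congruence of
  $A_1$.
\item The relation $\sim_i$ is a congruence of $\pr_iR$. For each $\bt\in R$,
  the class of $t_i$ is the set of $b$ with
  $(t_1,\dots,t_{i-1},b)\in\pr_{[i]}R$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $c\in R(a)\cap R(a')$ and $d\in R(a)$, then $R$ contains
$\ph((a,d),(a,c),(a',c))=(a',d)$. This gives the first part of~(a). Thus
nonempty sets $R(a)$, $R(a')$ are equal exactly when they have a common
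element, and applying $\ph$ to three common elements shows that this relation
is closed.

For~(b), if $\bg,\bh$ witness $t_i\sim_i b$, then $\ph(\bt,\bg,\bh)\in R$
begins with $t_1,\dots,t_{i-1},b$. Conversely, a tuple of $R$ that begins in
this way witnesses $t_i\sim_i b$ together with $\bt$. In particular, any two
values related to $t_i$ are related to each other, so $\sim_i$ is an
equivalence relation. It is closed because $\ph$ may be applied to three
witnessing pairs.
\end{proof}

Bulatov and Dalmau~\cite{BD06} showed how to solve closed constraints when
$\ph$ is given. The version below, with its time bound, is due to
Lagerkvist~\cite{Lag26}. We include the argument because we need the
projections that it computes along the way.

\begin{lemma}[\cite{BD06,Lag26}]\label{lem:solve}
Suppose that we are given a \maltsev operation $\ph$ on $D$ and an instance
$\Phi$ whose relations are closed and explicitly listed.
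\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item We can find a solution, or determine that there is none, in time
  polynomial in $q$ and the size of the input.
\item If $q$ and the arities are bounded, then in time $\bigO(mn^2)$ we can
  compute $\pr_{(I,i)}R_{\Phi_s}$ for all $s<m$ and $i\in[n]$, where $I$ is
  the scope of constraint $s+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent a nonempty closed $R\subseteq D^n$ by storing a witnessing pair
$\bg,\bh$ for each $i$ and each $a\sim_i b$. Call the map
$\by\mapsto\ph(\by,\bg,\bh)$ a \emph{move of level $i$}. There are at most
$nq^2$ moves. A move of level $i$ maps $R$ into itself, fixes the entries
before position $i$, and changes $y_i$ to $b$ if $y_i=a$. Hence the tuples of
$R$ that agree with $\bt\in R$ before position $i$ are exactly those reachable
from $\bt$ by moves of level at least $i$, since we can repeatedly correct the
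first entry that differs from the target.

Moves act coordinatewise. So a breadth-first search on projected tuples finds
the projection of this set on any $J$, together with one full tuple for each
projected tuple. The time is polynomial in $n$, $q$, $|J|$ and $|\pr_JR|$, and
is $\bigO(n)$ if $q$ and $|J|$ are bounded.

Let $R'=\{\bx\in R:\pr_I\bx\in H\}$. For each $i$, put $J=(I,i)$. A search
using all the moves finds $\pr_JR$, and hence a tuple $\bt\in R'$ with $t_i=a$
for each $a\in\pr_iR'$. If there are none, $R'$ is empty and we stop.
Otherwise, a search from $\bt$ with the moves of level at least $i$ finds the
$i$th entries of the tuples of $R'$ that agree with $\bt$ before position $i$.
By Lemma~\ref{lem:rect}(b), this gives witnesses for all forks $a\sim_i b$ of
$R'$. Thus $\bigO(nq)$ searches produce a representation of $R'$. A
representation of $D^n$ can be written down directly, and~(b) follows.

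For~(a), impose a constraint of arity $r$ as $r$ constraints, namely its
projections on its first $1,2,\dots,r$ places. Then every search has
$|\pr_JR|\leq q^2|H|$.
\end{proof}

The next lemma applies when $\ph$ exists but is not known. It is a simple case
of learning an automaton from queries (cf.~\cite{Ang87}), in which one test
string at each position is enough to separate the states.

\begin{lemma}\label{lem:learn}
Let $X=Q_1\times\dots\times Q_d$, where each $Q_i$ is a nonempty set of size
at most $q$ with a \maltsev operation. Let $\lambda$ be a function on $X$ with
at most $N$ values, such that $\lambda(\bx)=\lambda(\bx')$ defines a
congruence of $X$. After at most $dqN+1$ evaluations of $\lambda$, we can
answer any query of the following form without further evaluations: given a
set $\Lambda$ and values for some of the coordinates, find $\bx\in X$ with
these values and $\lambda(\bx)\in\Lambda$, or report that none exists. The
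preparation and the queries take polynomial time and make no use of the
operations.
\end{lemma}
\begin{proof}
Fix $\bc\in X$. The \emph{state} of $\bp\in Q_1\times\dots\times Q_i$ is
$\lambda(\bp,\bc')$, where $\bc'=(c_{i+1},\dots,c_d)$. If $\bp$ and $\bp'$
have the same state, then $\lambda(\bp,\bs)=\lambda(\bp',\bs)$ for every
suffix $\bs$. To see this, apply the operation to the first three rows on each
side of
\[
  \begin{array}{c@{\qquad}c}
    \bp & \bc'\\ \bp' & \bc'\\ \bp' & \bs\\ \hline \bp & \bs
  \end{array}
  \qquad\qquad
  \begin{array}{c@{\qquad}c}
    \bp' & \bc'\\ \bp' & \bc'\\ \bp' & \bs\\ \hline \bp' & \bs
  \end{array}
\]
Corresponding input rows are congruent, so the outputs are too.

Now build a layered graph. Layer~0 contains the empty prefix. For each $\bp$
in layer $i-1$ and each $a\in Q_i$, evaluate the state of $(\bp,a)$. Keep one
of these prefixes for each state that occurs, to form layer $i$, and join
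$\bp$ to the representative of $(\bp,a)$ by an edge labelled $a$. Each layer
has at most $N$ vertices. By induction and the previous paragraph, the path
labelled by any prefix ends at a vertex with the same state. In particular,
the path labelled $\bx$ ends at a vertex with state $\lambda(\bx)$. A query is
therefore a reachability problem in this graph.
\end{proof}

\section{Constructing a \maltsev polymorphism}
\label{sec:maltsev}

We first reduce to binary relations, by the familiar device of treating tuples
as new domain elements.

\begin{lemma}\label{lem:binary}
Finding a \maltsev polymorphism of $\Gamma$, or determining that there is
none, reduces in polynomial time to the same problem for a language of binary
relations.
\end{lemma}
\begin{proof}
Let $D'$ be the disjoint union of $D$ and the sets $H\in\Gamma$. Let $\Gamma'$
consist of $\{(a,a):a\in D\}$ and the relations
$B_{H,j}=\{(\bt,t_j):\bt\in H\}$, for each $H\in\Gamma$ and each position $j$
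of $H$. A \maltsev polymorphism of $\Gamma$ extends to one of $\Gamma'$: it
acts coordinatewise on each $H$, and sends a triple $(x,y,z)$ not contained in
one part of $D'$ to $z$ if $x=y$, and to $x$ otherwise. Conversely, let $\ph'$
be a \maltsev polymorphism of $\Gamma'$. Then $D$ is closed. For
$\bt,\bt',\bt''\in H$, closure of the $B_{H,j}$ shows that
$\ph'(\bt,\bt',\bt'')$ is a tuple of $H$ whose $j$th entry is
$\ph'(t_j,t'_j,t''_j)$. So the restriction of $\ph'$ to $D$ is a polymorphism
of $\Gamma$.
\end{proof}

Assume, then, that $\Gamma$ is binary and has a \maltsev polymorphism $\ph$.
We fix $\ph$ for the analysis, and ``closed'' refers to it, but the algorithm
has no access to it. A \emph{list instance} is an instance over $\Gamma$ in
which each variable $x_v$ is also restricted to a nonempty closed \emph{list}
$A_v\subseteq D$. An \emph{$\ell$-oracle} finds a solution, or reports that
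there is none, for any list instance whose lists have size at most $\ell$.

\begin{lemma}\label{lem:step}
Given an $\ell$-oracle, where $\ell\geq1$, we can solve list instances with
lists of size at most $\ell+1$ in polynomial time. The polynomial does not
depend on $\ell$ or $\Gamma$.
\end{lemma}
\begin{proof}
We maintain the lists $A_v$, which may shrink but only without losing
solutions. We also maintain a congruence $\theta_v$ of each $A_v$ whose
classes have size at most $\ell$. Initially $\theta_v$ is equality. Let
$Q_v=A_v/\theta_v$, and write $\hat\by$ for the image in $\prod_vQ_v$ of
$\by\in\prod_vA_v$. The algorithm makes a series of \emph{passes} through the
constraints. Each pass either solves the instance or reduces some $|Q_v|$, so
there are at most $nq$ passes.

Within a pass, let $R_s\subseteq\prod_vA_v$ be the set of solutions of the
first $s$ constraints, and let $\hat R_s$ be its image. For $s=0,1,\dots,m$ in
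turn, we find $I_s\subseteq[n]$ such that the projection
\[
   \pr_{I_s}\colon\ \hat R_s\ \longrightarrow\ X_s=\prod_{v\in I_s}Q_v
\]
is a bijection, together with a procedure for evaluating its inverse $e_s$. We
begin with $I_0=[n]$ and the identity map.

Suppose that we have $I_s$ and $e_s$, and that the next constraint is
$(x_u,x_v)\in H$. For $\bx\in X_s$, put
\[
   \lambda(\bx)=\{(y_u,y_v):\ \by\in R_s,\ \hat\by=e_s(\bx)\}.
\]
We can evaluate $\lambda(\bx)$ with at most $q^2$ oracle calls. Each call uses
the first $s$ constraints, takes the classes specified by $e_s(\bx)$ as its
lists, and further restricts $x_u$ and $x_v$ to singletons. The binary
relation $\{(\pr_{I_s}\hat\by,(y_u,y_v)):\by\in R_s\}$ is closed, and
$\lambda(\bx)$ is the nonempty set that it associates with $\bx$. By
Lemma~\ref{lem:rect}(a), $\lambda$ has at most $q^2$ values and satisfies the
hypothesis of Lemma~\ref{lem:learn}. We apply that lemma. We can then test
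whether any partial assignment extends to an element of the closed set
\[
   T=\{\bx\in X_s:\lambda(\bx)\cap H\neq\emptyset\}=\pr_{I_s}\hat R_{s+1},
\]
and find an extension if it does. If $T$ is empty, the instance has no
solution. Otherwise, for each $w\in I_s$, we compute $\pr_wT$ and the fork
relation $\sim_w$ of $T$. By Lemma~\ref{lem:rect}(b), it is enough to find one
tuple with each possible value at $w$, and test which values at $w$ can follow
its prefix. There are three cases.

\begin{enumerate}[label=(\roman*)]
\item Some $\pr_wT$ is a proper subset of $Q_w$. Replace $A_w$ by the union of
  the classes in $\pr_wT$, which is closed and loses no solutions. Restrict
  $\theta_w$ to it, and start a new pass.
\item Case~(i) does not apply, and some $\sim_w$ is neither equality nor the
  full relation on $Q_w$. Replace $\theta_w$ by the preimage of $\sim_w$, and
  start a new pass. The new congruence has fewer classes than the old one, but
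  at least two, so each has size at most $|A_w|-1\leq\ell$.
\item Neither case applies. Let $I_{s+1}$ be the set of $w\in I_s$ for which
  $\sim_w$ is the full relation. By Lemma~\ref{lem:rect}(b), a prefix of a
  tuple of $T$ can be continued at position $w$ by every element of $Q_w$ if
  $w\in I_{s+1}$, and by exactly one element otherwise. So the projection
  $T\to X_{s+1}$ is a bijection. Its inverse is evaluated by one query to the
  graph of Lemma~\ref{lem:learn}. Following this by $e_s$ gives $e_{s+1}$.
\end{enumerate}

An evaluation of $e_s$ consists of $s$ queries, one to each of the stored
graphs, so a pass takes polynomial time. If a pass reaches $s=m$, we evaluate
$e_m$ at any point. The resulting classes contain a solution, and one more
oracle call finds it.
\end{proof}

Using Lemma~\ref{lem:step} recursively would give a running time exponential
in $q$. We avoid this by using each level of the recursion only to find an
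operation, and then discarding it.

\begin{theorem}\label{thm:maltsev}
There is an algorithm that, in time polynomial in $\size{\Gamma}$, finds a
\maltsev polymorphism of $\Gamma$ or reports that there is none.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:binary}, we may take $\Gamma$ to be binary. Suppose first
that $\ph$ exists. For each $\bt\in D^3$ we maintain a closed set $S(\bt)$
containing the entries of $\bt$. Initially $S(\bt)=D$. Note that
$\ph(\bt)\in S(\bt)$.

For $\ell\in[q]$, let $T_\ell=\{\bt:|S(\bt)|\leq\ell\}$, and define a list
instance $\Psi_\ell$ with a variable $x_\bt$ for each $\bt\in T_\ell$. The
list of $x_\bt$ is $\{a\}$ if $\bt$ has the form $(a,b,b)$ or $(b,b,a)$, and
is $S(\bt)$ otherwise. There is a constraint $(x_\bs,x_\bt)\in H$ whenever
$\bs,\bt\in T_\ell$, $H\in\Gamma$ and $(s_j,t_j)\in H$ for $j=1,2,3$. This
instance has polynomial size, its lists have size at most $\ell$, and the
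restriction of $\ph$ to $T_\ell$ is a solution. Any solution extends to a
\maltsev operation $\ph_\ell$ on $D$, by giving the triples outside $T_\ell$
their forced values where they have them, and arbitrary values otherwise.
Since $T_q=D^3$, the operation $\ph_q$ is a polymorphism of $\Gamma$.

The lists of $\Psi_1$ are singletons, so $\ph_1$ is immediate. Given
$\ph_\ell$ with $\ell<q$, we solve $\Psi_{\ell+1}$ by Lemma~\ref{lem:step},
answering its oracle calls as follows. Let the lists in a call be $A_v$. They
are closed and have size at most $\ell$.

If $S(\bt)\not\subseteq A_v$ for some $v$ and some $\bt\in A_v^3$, replace
$S(\bt)$ by $S(\bt)\cap A_v$. This is a smaller closed set containing the
entries of $\bt$. Then abandon the current computation and begin again from
$\ell=1$, keeping the sets $S(\cdot)$. This can happen at most $q^4$ times.

Otherwise, every $\bt\in A_v^3$ lies in $T_\ell$ and has
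$\ph_\ell(\bt)\in S(\bt)\subseteq A_v$. So each $A_v$ is closed under
$\ph_\ell$. By the constraints of $\Psi_\ell$, so is each relation
$H\cap(A_u\times A_v)$ with $H\in\Gamma$. Hence Lemma~\ref{lem:solve}(a),
applied with the known operation $\ph_\ell$, answers the call in polynomial
time.

Between restarts there are fewer than $q$ applications of
Lemma~\ref{lem:step}, none nested inside another. So we obtain $\ph_q$ within
a fixed polynomial time bound.

For an arbitrary input, run this procedure, stopping it if it exceeds that
bound or reaches a step that cannot be carried out. Check directly whether it
has produced a \maltsev polymorphism. If it has not, none exists.
\end{proof}

\section{Counting problems}
\label{sec:counting}

A \emph{weighted language} $\cF$ is a finite set of functions
$f\colon D^r\to\nnrats$ of positive arity, none identically zero. Each is
presented by listing the tuples of its support $\supp f$ with their values in
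binary, and $\size{\cF}$ is $q$ plus the length of this description. We write
$\Gamma_{\!\cF}$ for the language of supports. A relation is identified with
its indicator function, so unweighted languages are a special case. An
instance $\Phi$ now applies functions $f_1,\dots,f_m\in\cF$ to scopes
$I_1,\dots,I_m$, and $\numcsp(\cF)$ is the problem of computing
\[
   Z(\Phi)=\sum_{\bx\in D^n}W_\Phi(\bx),\qquad\text{where}\quad
   W_\Phi(\bx)=\prod_{s=1}^m f_s(\pr_{I_s}\bx).
\]

\subsection{Balance}

A non-negative matrix is a \emph{rank-one block matrix} if any two nonzero
rows are proportional or have disjoint supports. Equivalently, its nonzero
entries form positive blocks of rank one, no two of which share a row or a
column.

Let $A$ be a finite set and $W\colon A^n\to\nnrats$. The \emph{marginal} of
$W$ on an index sequence $J$ is
\[
   W^J(\bt)=\sum_{\bx:\ \pr_J\bx=\bt}W(\bx).
\]
We call $W$ \emph{balanced} if $(\ba,\bc)\mapsto W^{(I,J)}(\ba,\bc)$ is a
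rank-one block matrix whenever $I$ and $J$ are nonempty and no index occurs
twice in $(I,J)$. Following~\cite{CCL16}, $\cF$ is \emph{balanced} if every
$W_\Phi$ is balanced. Following~\cite{DR13}, an unweighted $\Gamma$ is
\emph{strongly balanced} if the indicator function of every pp-definable
relation $R\subseteq D^k\times D^{k'}\times D^{k''}$, with $k,k',k''\geq1$,
has a rank-one block matrix as its marginal on the first two factors.

\begin{theorem}[\cite{Bul13,DR13,CCL16}]\label{thm:hard}
If $\Gamma$ is not strongly balanced, then $\numcsp(\Gamma)$ is
\nump-complete. If $\cF$ is not balanced, then $\numcsp(\cF)$ is \nump-hard.
\end{theorem}

Dyer and Richerby characterise rank-one block matrices with rectangular
support by an identity of degree six, and remark that degree five is possible.
We use the following form, which needs no assumption on the support.

\begin{lemma}\label{lem:five}
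A non-negative matrix $M$ is a rank-one block matrix if, and only if,
\begin{equation}\label{eq:five}
  M(a,c)^2\,M(a,d)\,M(b,d)^2\ =\ M(a,c)\,M(a,d)^2\,M(b,d)\,M(b,c)
\end{equation}
for all rows $a,b$ and columns $c,d$.
\end{lemma}
\begin{proof}
The identity says that $M(a,c)M(b,d)=M(a,d)M(b,c)$ whenever $M(a,c)$, $M(a,d)$
and $M(b,d)$ are positive. Taken together with the same statement with $a$ and
$b$ exchanged, it says that two rows which are positive in a common column $d$
are proportional.
\end{proof}

\begin{lemma}\label{lem:closure}
If $W$ is balanced, so is its product with the indicator of a condition
$x_v=a$. If $W_1,\dots,W_k\colon A^n\to\nnrats$ are balanced, so is their
tensor product, regarded as a function on $(A^k)^n$.
\end{lemma}
\begin{proof}
If $v$ occurs in $(I,J)$, the condition $x_v=a$ replaces some rows or columns
of the matrix for $I,J$ by zeros. If not, the new matrix is a submatrix of the
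old matrix for $(I,v),J$. Both operations preserve~\eqref{eq:five}. The
matrices of a tensor product are the Kronecker products of those of its
factors, and these also preserve~\eqref{eq:five}.
\end{proof}

\subsection{The product formula}

Cai, Chen and Lu~\cite{CCL16} use the fact that a balanced function agrees, on
its support, with a product of unary functions. What matters for us is that
the factors can be written down from the single-variable marginals.

Let $W$ be balanced, let $Z$ be the sum of its values, and let $z_i=W^{(i)}$.
Given any index sequence $J=(j_1,\dots,j_k)$, let $S=\pr_J\supp W$, let
$\sim_1,\dots,\sim_k$ be the fork relations of $S$, and put
\begin{equation}\label{eq:y}
   y_h(a)=\sum_{b:\ b\,\sim_h a}z_{j_h}(b)\qquad(h\in[k]).
\end{equation}
This is positive if $a\in\pr_hS$.

\begin{lemma}\label{lem:product}
For every $\bt\in S$, we have
$\displaystyle W^J(\bt)=Z\prod_{h=1}^k\frac{z_{j_h}(t_h)}{y_h(t_h)}$.
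\end{lemma}
\begin{proof}
Write $G_h$ for the marginal on $(j_1,\dots,j_h)$, so $G_0=Z$. Regard $G_h$ as
a matrix whose columns are indexed by its last argument. It is a rank-one
block matrix. If $h=1$ it has one row, and if $j_h$ repeats an earlier index,
each row has at most one nonzero entry. In the remaining case it is one of the
matrices in the definition of balance, with zero rows added if there are
repetitions among $j_1,\dots,j_{h-1}$.

In a positive block of rank one, each entry is the product of its row total
and column total, divided by the total of the block. For the entry
$G_h(t_1,\dots,t_h)$, the row total is $G_{h-1}(t_1,\dots,t_{h-1})$ and the
column total is $z_{j_h}(t_h)$. The columns of its block are the $b$ with
$b\sim_h t_h$, so the block total is $y_h(t_h)$. Thus
\[
   G_h(t_1,\dots,t_h)=G_{h-1}(t_1,\dots,t_{h-1})\,
                      \frac{z_{j_h}(t_h)}{y_h(t_h)}\,,
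\]
and the result follows by induction on $h$.
\end{proof}

\begin{corollary}\label{cor:update}
Let $W$ be balanced, and let $W'(\bx)=W(\bx)f(\pr_I\bx)$ for any non-negative
$f$ of arity $r$. For $i\in[n]$, take $J=(I,i)$ above. Then the marginal of
$W'$ on $i$ is
\begin{equation}\label{eq:update}
   z'_i(a)\ =\ \sum_{\substack{\bt\in\supp f\\ (\bt,a)\in S}}
      f(\bt)\,Z\prod_{h=1}^{r+1}\frac{z_{j_h}(t_h)}{y_h(t_h)}\,,
   \qquad\text{where } t_{r+1}=a.
\end{equation}
\end{corollary}
\begin{proof}
We have $z'_i(a)=\sum_\bt f(\bt)W^J(\bt,a)$. Apply Lemma~\ref{lem:product} to
the nonzero terms.
\end{proof}

Note that $W'$ is not assumed to be balanced. This will be essential in
Section~\ref{sec:decide}.

\subsection{The fifth power}
\label{sec:power}

Let $\bD=D^5$. For $f\in\cF$ of arity $r$, define $\bar f$ on $\bD^r$ by
$\bar f(e_1,\dots,e_r)=\prod_{k=1}^5f(e_{1,k},\dots,e_{r,k})$, and let
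$\bar\Gamma$ consist of the supports of the $\bar f$. The set $C\subseteq\bD$
of \emph{constants} consists of all tuples of the forms $(a,a,a,b,b)$ and
$(c,c,d,d,d)$. Define $\sigma_0,\sigma_1\colon C\to\bD$ by letting $\sigma_0$
be the inclusion and
\[
  \sigma_1(a,a,a,b,b)=(a,a,a,b,b),\qquad
  \sigma_1(c,c,d,d,d)=(c,d,d,d,c).
\]
A tuple has both forms only if its entries are all equal, and the same is true
of the two forms on the right. So $\sigma_1$ is well defined and injective.

A \emph{pinning} of $\Phi$ is a partial function $\pi\colon[n]\to C$. For
$\eps\in\{0,1\}$ and $\bx\in\bD^n$, put
\[
  \bar W_{\Phi,\pi,\eps}(\bx)=
  \begin{cases}
    \prod_{s}\bar f_s(\pr_{I_s}\bx)
       &\text{if $x_v=\sigma_\eps(\pi(v))$ wherever $\pi(v)$ is defined,}\\
    0  &\text{otherwise,}
  \end{cases}
\]
and let $Z_\eps(\Phi,\pi)$ be the sum of its values. This function is the
tensor product of five copies of $W_\Phi$, each with some variables fixed.

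\begin{lemma}\label{lem:pins}
$W_\Phi$ is balanced if, and only if, $Z_0(\Phi,\pi)=Z_1(\Phi,\pi)$ for every
pinning $\pi$.
\end{lemma}
\begin{proof}
Let $I$ list the variables pinned to constants of the first form, and $J$
those pinned to constants of the second, assigning any ambiguous variable to
either. The pins specify tuples $\ba,\bb$ on $I$ and $\bc,\bd$ on $J$, and
every choice of disjoint $I,J$ and such tuples arises from a pinning.
Factorising over the five coordinates shows that $Z_0(\Phi,\pi)$ and
$Z_1(\Phi,\pi)$ are the left and right sides of~\eqref{eq:five} for the matrix
$W_\Phi^{(I,J)}$, with rows $\ba,\bb$ and columns $\bc,\bd$. If $I$ or $J$ is
empty, the matrix has a single row or column and~\eqref{eq:five} is automatic.
The result follows from Lemma~\ref{lem:five}.
\end{proof}

The next lemma is proved by Lov\'asz's method~\cite{Lov67}, as are its
counterparts in~\cite{DR13,CCL16}; see also~\cite{You22,LM26}. The difference
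is that we name all the constants at once.

\begin{lemma}\label{lem:auto}
If $\cF$ is balanced, there is a permutation $\eta$ of $\bD$ that extends
$\sigma_1$ and satisfies $\bar f(\eta(\bt))=\bar f(\bt)$ for all $f\in\cF$ and
all $\bt$.
\end{lemma}
\begin{proof}
For an injective pinning $\pi$, let $Y_\eps(\Phi,\pi)$ be the part of
$Z_\eps(\Phi,\pi)$ contributed by assignments with distinct entries.
Classifying assignments by which entries are equal gives
\[
   Z_\eps(\Phi,\pi)=\sum_\rho Y_\eps(\Phi/\rho,\pi/\rho).
\]
Here $\rho$ ranges over the partitions of the variables that keep the pinned
variables apart, and $\Phi/\rho$ identifies the variables in each part. The
range is the same for both values of $\eps$, since $\sigma_0$ and $\sigma_1$
are injective. Lemma~\ref{lem:pins} and induction on the number of variables
now give $Y_0(\Phi,\pi)=Y_1(\Phi,\pi)$.

Take the variables to be the elements of $\bD$, and let $\pi$ be the identity
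on $C$. For each $f$ and each $\bt\in\supp\bar f$, apply $f$ to the scope
$\bt$ some number $k_{f,\bt}\geq1$ of times. Then
\begin{equation}\label{eq:chars}
  \sum_{\eta\supseteq\sigma_0}\ \prod_{f,\bt}\bar f(\eta(\bt))^{k_{f,\bt}}
  \ =\ \sum_{\eta\supseteq\sigma_1}\
        \prod_{f,\bt}\bar f(\eta(\bt))^{k_{f,\bt}},
\end{equation}
where we need only sum over the permutations $\eta$ that map each
$\supp\bar f$ into, and hence onto, itself. Each term is an exponential
function of the vector $(k_{f,\bt})$, with positive bases
$\bar f(\eta(\bt))$. Exponential functions with distinct vectors of bases are
linearly independent, by the Vandermonde determinant applied to one exponent
at a time. The identity permutation contributes the bases $\bar f(\bt)$ to the
left of~\eqref{eq:chars}, so some $\eta$ contributes the same bases to the
right.
\end{proof}

This gives short proofs of two known facts~\cite{DR13,CCL16}.

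\begin{corollary}\label{cor:known}
If $\cF$ is balanced, then $\Gamma_{\!\cF}$ has a \maltsev polymorphism. An
unweighted language is balanced if, and only if, it is strongly balanced.
\end{corollary}
\begin{proof}
Let $\ph(a,b,c)$ be the fifth entry of $\eta(a,a,b,c,c)$. This is a
polymorphism because $\eta$ is an endomorphism of $\bar\Gamma$, and it is a
\maltsev operation because $\eta$ extends $\sigma_1$.

If $\Gamma$ is balanced and $R$ is pp-definable, then $\eta$ permutes the
fifth power of $R$. It takes the tuples with prescribed constants in given
positions bijectively to those with their images under $\sigma_1$ in these
positions. As in Lemma~\ref{lem:pins}, this is~\eqref{eq:five} for the
marginals of the indicator of $R$. Conversely, $q\,W_\Phi^{(I,J)}$ is one of
the matrices in the definition of strong balance, for the relation obtained by
reordering the columns of $R_\Phi\times D$.
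\end{proof}

\section{The dichotomy theorem}
\label{sec:dichotomy}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $\cF$ range over the weighted languages, on all finite domains and with
all arities.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Whether $\cF$ is balanced can be decided in time polynomial in
  $\size{\cF}$. In particular, whether $\Gamma$ is strongly balanced can be
  decided in time polynomial in $\size{\Gamma}$.
\item There is a single algorithm that, given a balanced $\cF$ and an instance
  $\Phi$, computes $Z(\Phi)$ in time polynomial in $\size{\cF}+\size{\Phi}$.
\item For a fixed balanced $\cF$, an instance with $n$ variables and $m\geq1$
  constraints can be evaluated with $\bigO(mn^2)$ word operations and
  $\bigO(mn)$ arithmetic operations on integers of $\bigO(m+n)$ bits. In the
  unweighted case, the integers have $\bigO(n)$ bits.
\item If $\cF$ is not balanced, then $\numcsp(\cF)$ is \nump-hard, and is
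  \nump-complete in the unweighted case.
\end{enumerate}
\end{theorem}
\begin{proof}
Part~(a) is Theorem~\ref{thm:test} in Section~\ref{sec:decide}, with
Corollary~\ref{cor:known}. Parts~(b) and~(c) are proved in
Section~\ref{sec:alg}. Part~(d) is the known Theorem~\ref{thm:hard}, again
with Corollary~\ref{cor:known}.
\end{proof}

\subsection{The counting algorithm}
\label{sec:alg}

\begin{lemma}\label{lem:count}
Parts \textup{(b)} and \textup{(c)} of Theorem~\ref{thm:main} hold.
\end{lemma}
\begin{proof}
Multiply each function by a common denominator of its values. This preserves
balance and changes $Z(\Phi)$ by a known factor, so we may assume integer
weights. By Corollary~\ref{cor:known} and Theorem~\ref{thm:maltsev}, we can
find a \maltsev polymorphism of $\Gamma_{\!\cF}$ in polynomial time.

For $s=0,1,\dots,m$, we compute the $nq$ numbers
$z_i(a)=W_{\Phi_s}^{(i)}(a)$. Their sum over $a$, for any one $i$, is
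$Z(\Phi_s)$. When $s=0$ they are all $q^{n-1}$. Since $W_{\Phi_s}$ is
balanced, we pass from $s$ to $s+1$ by~\eqref{eq:update}.

That sum has at most $|\supp f|$ terms. To evaluate it, we must decide whether
$(\bt,a)\in S$ and, if so, find the $\sim_h$-class of each $t_h$. By
Lemma~\ref{lem:rect}(b), that class is the set of $b$ for which the supports
of the constraints of $\Phi_s$ can be satisfied with
\[
   x_{j_1}=t_1,\quad\dots,\quad x_{j_{h-1}}=t_{h-1},\quad x_{j_h}=b.
\]
Singletons are closed, so Lemma~\ref{lem:solve}(a) answers all these questions
in polynomial time. We never list $S$, which may be exponentially large.

Each stored number is a sum of at most $q^n$ products of at most $m$ weights,
so it has polynomially many bits. Each term of~\eqref{eq:update} is the
integer $f(\bt)W_{\Phi_s}^J(\bt,a)$, and is obtained by $\bigO(r)$
multiplications and one exact division. This proves~(b).

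If $\cF$ is fixed, Lemma~\ref{lem:solve}(b) supplies all the relations $S$ in
total time $\bigO(mn^2)$. Each has bounded size, so each $z'_i(a)$ takes
$\bigO(1)$ further operations. The stored numbers have $\bigO(m+n)$ bits, and
are at most $q^n$ in the unweighted case. Only boundedly many are multiplied
together at a time. This proves~(c).
\end{proof}

\section{Decidability in polynomial time}
\label{sec:decide}

It remains to solve the following problem, which contains the problem \strbal
of~\cite{DR13}.

\medskip
\begin{tabular}{ll}
\multicolumn{2}{l}{\textsc{Balance}}\\
\quad\textsf{Instance}: & A finite domain $D$ and a weighted language $\cF$
                          on $D$.\\
\quad\textsf{Question}: & Is $\cF$ balanced?
\end{tabular}
\medskip

We first apply Theorem~\ref{thm:maltsev} to $\Gamma_{\!\cF}$. If there is no
\maltsev polymorphism, we reject, as Corollary~\ref{cor:known} allows. So
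assume that we have one. Applied coordinatewise, it is also a \maltsev
polymorphism of $\bar\Gamma$. We add to $\cF$ the unary function $\one$ with
constant value~1, which does not change the set of functions $W_\Phi$.

\subsection{Definitions and notation}

We use the notation of Section~\ref{sec:power}, and call $\eps\in\{0,1\}$ a
\emph{side}. For sides $\eps,\delta$ and tuples $\bt,\bt'\in\bD^k$, write
$(\eps,\bt)\to(\delta,\bt')$ if $\bar\Gamma$ has an endomorphism $g$ such that
\[
   g(\bt)=\bt'\qquad\text{and}\qquad
   g(\sigma_\eps(c))=\sigma_\delta(c)\quad\text{for all }c\in C.
\]
This relation is reflexive and transitive. We say that $(\eps,\bt)$ and
$(\delta,\bt')$ have the same \emph{type} if it holds in both directions. Note
that $g$ need not be injective, and that it need not preserve weights.

\begin{lemma}\label{lem:types}
Equality of types can be decided in time polynomial in $\size{\cF}$ and $k$.
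Further, fix $\Phi$, $\pi$ and $J$, and let
$S_\eps=\pr_J\supp\bar W_{\Phi,\pi,\eps}$, with fork relations
$\sim_{h,\eps}$. Then the type of $(\eps,\bt)$ determines whether
$\bt\in S_\eps$, and the type of $(\eps,(e',e))$ determines whether
$e'\sim_{h,\eps}e$.
\end{lemma}
\begin{proof}
The endomorphisms of $\bar\Gamma$ are the solutions of an instance with a
variable for each element of $\bD$ and a constraint for each tuple of each
$\supp\bar f$. Since $|\supp\bar f|=|\supp f|^5$, this instance has polynomial
size. The conditions on $g$ are singleton constraints, so
Lemma~\ref{lem:solve}(a) applies.

If $g$ witnesses $(\eps,\bt)\to(\delta,\bt')$, it maps
$\supp\bar W_{\Phi,\pi,\eps}$ into $\supp\bar W_{\Phi,\pi,\delta}$, and so
maps $S_\eps$ into $S_\delta$. It also maps two tuples with a common prefix to
two tuples with a common prefix. This gives both remaining statements.
\end{proof}

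\subsection{Colour refinement}

A \emph{point} is a pair $(\eps,e)\in\{0,1\}\times\bD$. Given a colouring
$\chi$ of the points, the \emph{signature} of $(\eps,e)$ consists of
$\chi(\eps,e)$ and the multiset of records
\[
  \Big(f,\ \ \bar f(\bt),\ \ \type\big(\eps,(\bt,e)\big),\ \
       \chi(\eps,t_1),\ \dots,\ \chi(\eps,t_r)\Big),
\]
one for each $f\in\cF$ and each $\bt\in\supp\bar f$, where $r$ is the arity of
$f$. The test is as follows.

\begin{enumerate}
\item Give all points the same colour.
\item Recolour the points so that two receive the same colour exactly when
  they have the same signature. Repeat until the partition into colour classes
  stops changing.
\item Accept if every colour occurs equally often on the two sides, and reject
  otherwise.
\end{enumerate}

Each round refines the partition, so there are at most $2q^5$ rounds. There
are polynomially many records, and they can be compared by
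Lemma~\ref{lem:types}. Hence the test runs in polynomial time. The final
colouring $\chi$ has the following property.

\begin{enumerate}[label=($*$)]
\item If $\chi(\eps,e)=\chi(\delta,e')$ then, for each $f\in\cF$, there is a
  bijection $\bt\mapsto\bt'$ of $\supp\bar f$ such that
  $\bar f(\bt)=\bar f(\bt')$, the pairs $(\eps,(\bt,e))$ and
  $(\delta,(\bt',e'))$ have the same type, and
  $\chi(\eps,t_h)=\chi(\delta,t'_h)$ for all $h$.
\end{enumerate}

\subsection{Correctness}

\begin{lemma}\label{lem:complete}
If $\cF$ is balanced, the test accepts.
\end{lemma}
\begin{proof}
Let $\eta$ be given by Lemma~\ref{lem:auto}. Both $\eta$ and $\eta^{-1}$ are
endomorphisms of $\bar\Gamma$, so $(0,\bt)$ and $(1,\eta(\bt))$ have the same
type for every $\bt$. Also, $\eta$ permutes each $\supp\bar f$ and preserves
weights. By induction on the rounds, $(0,e)$ and $(1,\eta(e))$ always have the
same colour.
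\end{proof}

\begin{lemma}\label{lem:sound}
If the test accepts, $\cF$ is balanced.
\end{lemma}
\begin{proof}
Call a function on points \emph{invariant} if it is constant on each class of
the final colouring. Since the test accepts, an invariant function has the
same sum on the two sides.

Fix an instance $\Phi$. For $0\leq s\leq m$, a pinning $\pi$ and $i\in[n]$,
let $z_{s,\pi,i}(\eps,e)$ be the value at $e$ of the marginal of
$\bar W_{\Phi_s,\pi,\eps}$ on $i$. We prove the following statement by
induction on $s$.

\begin{enumerate}[label=($\mathrm{H}_s$),leftmargin=4em]
\item The function $z_{s,\pi,i}$ is invariant for every $\pi$ and every $i$.
\end{enumerate}

\noindent Summing over each side shows that $(\mathrm{H}_s)$ implies
\begin{equation}\label{eq:totals}
   Z_0(\Phi_s,\pi)=Z_1(\Phi_s,\pi)\qquad\text{for every }\pi,
\end{equation}
and hence, by Lemma~\ref{lem:pins}, that $W_{\Phi_s}$ is balanced. So
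$(\mathrm{H}_m)$ will complete the proof.

Let $s=0$. If $i$ is not pinned, $z_{0,\pi,i}$ is constant. If $\pi(i)=c$, it
is a constant multiple of the indicator of $e=\sigma_\eps(c)$. In each case
the constant is the same on both sides. By~($*$) with $f=\one$, two points of
the same colour have the same type as 1-tuples, and the type determines
whether $e=\sigma_\eps(c)$. This proves $(\mathrm{H}_0)$.

Now assume $(\mathrm{H}_s)$ for some $s<m$. Let the next constraint apply $f$,
of arity $r$, to the scope $I$. Fix $\pi$ and $i$, and put
$J=(I,i)=(j_1,\dots,j_{r+1})$. As noted above, $W_{\Phi_s}$ is balanced. By
Lemma~\ref{lem:closure}, so is $\bar W_{\Phi_s,\pi,\eps}$, for each $\eps$. We
may therefore apply Corollary~\ref{cor:update} on both sides, with the domain
$\bD$ and the function $\bar f$. Let $S_\eps$ and $\sim_{h,\eps}$ be as in
Lemma~\ref{lem:types}, for the instance $\Phi_s$. We obtain
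\begin{equation}\label{eq:twosides}
  z_{s+1,\pi,i}(\eps,e)\ =\
  \sum_{\substack{\bt\in\supp\bar f\\ (\bt,e)\in S_\eps}}
  \bar f(\bt)\,Z_\eps(\Phi_s,\pi)\prod_{h=1}^{r+1}
  \frac{z_{s,\pi,j_h}(\eps,t_h)}{y_h(\eps,t_h)}\,,
\end{equation}
where $t_{r+1}=e$ and, as in~\eqref{eq:y},
\[
   y_h(\eps,e)=\sum_{e':\ e'\sim_{h,\eps}\,e}z_{s,\pi,j_h}(\eps,e').
\]

Each $y_h$ is invariant. Indeed, for two points of the same colour, ($*$) with
$f=\one$ gives a bijection between the choices of $e'\in\bD$. It preserves the
condition $e'\sim_{h,\eps}e$, by Lemma~\ref{lem:types}, and it preserves the
summand, by $(\mathrm{H}_s)$.

Finally, compare~\eqref{eq:twosides} at two points of the same colour, using
the bijection that~($*$) gives for $f$. It preserves the condition
$(\bt,e)\in S_\eps$, by Lemma~\ref{lem:types}. It preserves $\bar f(\bt)$. It
preserves the colour of each $(\eps,t_h)$, including $h=r+1$, and hence the
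values of the invariant functions $z_{s,\pi,j_h}$ and $y_h$. The factor
$Z_\eps(\Phi_s,\pi)$ does not depend on the side, by~\eqref{eq:totals}. So the
two sums are equal term by term, which proves $(\mathrm{H}_{s+1})$.
\end{proof}

\begin{theorem}\label{thm:test}
\textsc{Balance} and \strbal are in \ptime.
\end{theorem}
\begin{proof}
The search for a polymorphism and the refinement both take polynomial time.
The answer is correct by Corollary~\ref{cor:known} and
Lemmas~\ref{lem:complete} and~\ref{lem:sound}. For \strbal, apply the
algorithm to the indicator functions of the relations and use
Corollary~\ref{cor:known} again.
\end{proof}

\begin{remark}
Strong balance is equivalent to Bulatov's criterion of congruence
singularity~\cite{DR13}, so that criterion can also be tested in polynomial
time.
\end{remark}

\begin{remark}
The decision procedure in~\cite{DR13} examines only matrices whose rows and
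columns are indexed by single variables, and assumes $\fp\neq\nump$ to pass
from these to strong balance. Our constants handle any number of row and
column variables, so no such assumption arises.
\end{remark}

\begin{remark}
The proof of correctness applies to arbitrary non-negative real weights, and
the test uses the weights only to decide whether two products of five of them
are equal. So Theorem~\ref{thm:main}(a) holds for any representation in which
this can be done in polynomial time. This includes algebraic numbers given by
minimal polynomials and isolating intervals.
\end{remark}

\section{Conclusions}
\label{sec:conclude}

The boundary between the easy and hard cases of \numcsp, with or without
non-negative weights, can be located in polynomial time. On the easy side, one
polynomial-time algorithm serves for every language.

The degree of the polynomial in Theorem~\ref{thm:test} is large, and we have
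not tried to reduce it. Much of the cost comes from computing types in the
fifth power. It would be useful to have a test that works in $D$ itself.

A second question is the position of \strbal inside \ptime. We do not know
whether it is \ptime-complete or has an efficient parallel algorithm.

A third concerns complex weights, where the criterion of Cai and
Chen~\cite{CC17} is now known to be decidable~\cite{LM26}. Our argument does
not cover this case. When terms can cancel, the support of a marginal need not
be the projection of the support, and Lemma~\ref{lem:product} is no longer
available. Is that criterion nevertheless decidable in polynomial time?

\end{document}
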